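\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem*{red}{Reminder}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\f}{\mathcal{F}}
\newcommand{\Pa}{\mathcal{P}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\grad}{grad}

\begin{document}

\title[Pointwise Taut Manifolds of Type $A_2$]{Pointwise Taut Manifolds and Symmetric Spaces of Type $A_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C35, Secondary 53C22, 53C24, 53C42}

\begin{abstract}
We prove the conjecture of Terng and Thorbergsson on pointwise taut metrics for the symmetric spaces $SU(3)/SO(3)$, $SU(3)$, $SU(6)/Sp(3)$ and $E_6/F_4$. A closed pointwise taut Riemannian manifold that is homotopy equivalent to one of these spaces is isometric to it up to scaling. No symmetry or curvature assumption is made. In particular, a metric on $SU(3)$ all of whose conjugate points have even multiplicity is isometric to a bi-invariant one. The proof recovers Cartan's isoparametric cubic from the shortest geodesic loops and shows that it is parallel.
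\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A point $p$ of a complete Riemannian manifold $M$ is \emph{taut} if, for some field of coefficients, the energy on the space of paths from $p$ to $q$ is a perfect Morse function whenever $q$ is not conjugate to $p$ \cite{GH, TT}. As in \cite{Le}, we call $M$ \emph{pointwise taut} if all of its points are taut. Wiesendorf proved in \cite{W14} that one may always use the field $\Z_2$, and that $M$ is pointwise taut exactly when the energy is a Morse-Bott function for every pair of endpoints. He also showed that a closed singular Riemannian foliation with an orbifold quotient is taut if and only if this quotient is covered by a pointwise taut manifold. To understand these foliations one therefore has to know the pointwise taut manifolds.

Symmetric spaces are pointwise taut by the work of Bott and Samelson \cite{BS}. Terng and Thorbergsson \cite{TT} conjectured a converse, which is also discussed in \cite{W14}: \emph{a closed pointwise taut manifold that is homotopy equivalent to a compact symmetric space is symmetric.} For tori this is the Hopf conjecture, proved by Burago and Ivanov \cite{BI}. In rank one it is equivalent to the Blaschke conjecture \cite{TT}. The latter is classical for spheres \cite{Be}, and a general proof has been announced in \cite{OAI}. Dimensions three and four were studied in \cite{Le}.

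For irreducible spaces of higher rank the results known to us assume homogeneity. The closest ones are due to Wiesendorf \cite{W26a, W26b}. Addressing a question of Gorodski, he shows that a pointwise taut \emph{left invariant} metric on a compact simple Lie group of rank at most three is bi-invariant.

We prove the conjecture, for arbitrary smooth metrics, for the simply connected compact symmetric spaces with root system $A_2$. These are
\begin{gather*}
M_1=SU(3)/SO(3),\qquad M_2=SU(3),\\
M_4=SU(6)/Sp(3),\qquad M_8=E_6/F_4 .
\end{gather*}
The space $M_d$ has dimension $3d+2$. Its cut locus is the suspension of the projective plane over the normed division algebra $\K$ of dimension $d$, and so $M_d$ satisfies the following condition (cf. \cite{MT}).
\begin{itemize}
\item[$(*)$] $M$ is closed and simply connected, and there is a class $y$ of degree $d+1$ such that $1,\ y,\ \Sq^dy,\ y\cdot \Sq^dy$ is a basis of $H^*(M;\Z_2)$.
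\end{itemize}
This is all that we use of the homotopy type.\\

\noindent\textbf{Theorem A}
\emph{Let $d\in\{1,2,4,8\}$ and let $M$ be a pointwise taut Riemannian manifold satisfying $(*)$. Then, after scaling, $M$ is isometric to the symmetric space $M_d$.}\\

To our knowledge these are the first irreducible spaces of rank greater than one for which the conjecture is established. We do not prove it for any other space. Since tautness passes to coverings, a closed pointwise taut manifold homotopy equivalent to a finite quotient of $M_d$ is locally symmetric.

For even $d$ the theorem can be stated without any reference to homology. The Morse theory of a compact Lie group rests on the fact that the conjugate points of a bi-invariant metric have even multiplicity. On $SU(3)$ this property determines the metric.\\

\noindent\textbf{Theorem B}
\emph{Let $g$ be a Riemannian metric on $SU(3)$, $SU(6)/Sp(3)$ or $E_6/F_4$ all of whose conjugate points have even multiplicity. Then $g$ is isometric to a multiple of the symmetric metric.}\\

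Together with \cite{W14}, Theorem A also determines the transverse geometry of the corresponding taut foliations.\\

\noindent\textbf{Theorem C}
\emph{Let $\f$ be a closed singular Riemannian foliation on a complete Riemannian manifold. Assume that its quotient is a good orbifold whose universal covering $N$ satisfies $(*)$ for some $d\in\{1,2,4,8\}$. Then $\f$ is taut if and only if $N$ is isometric to $M_d$ up to scaling.}\\

The proof of Theorem A has a topological and a geometric part. In Section \ref{sec:two} we show that the Bott-Samelson class of a geodesic of index $2d$ does not depend on the end from which the cycle is built. Reversal of paths therefore permutes these classes, and this forces the family of shortest loops at a point $p$ to be large. These loops turn out to be closed geodesics whose initial vectors form a Dupin hypersurface $C_p$ with three principal curvatures in the unit sphere of $T_pM$. For left invariant metrics, the shortest loops and their fibration over the midpoints are studied in \cite{W26a}.

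In Section \ref{sec:three} we use a theorem of Miyaoka \cite{Mi} to describe $C_p$ as the zero set of the determinant of Hermitian $3\times3$ matrices. The union of the $C_p$ is invariant under the geodesic flow. This alone does not make the determinant parallel, as the nearly integrable structures of Bobie\'nski and Nurowski \cite{BN, N} show. So we use tautness once more, for geodesics that follow the closed ones for a long time. Their critical manifolds converge to round spheres inside the hypersurfaces $C_p$, and such spheres are rigid. From this we obtain commuting first integrals and then a parallel cubic form. The holonomy theorem of Berger and Simons finishes the proof.

\section{Pointwise Taut Manifolds}
\label{sec:two}

Manifolds are connected and of class $C^\infty$, and (co-)homology has coefficients in $\Z_2$. Throughout, $(M,g)$ is a closed, simply connected, pointwise taut manifold of dimension $n$, and $SM$ is its unit tangent bundle.

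\subsection{Critical Manifolds}

Let $\Pa(p,q)$ be the space of $H^1$-paths $[0,1]\to M$ from $p$ to $q$, with energy $E(c)=\int\|\dot c\|^2$. By \cite[Theorem B]{W14} and \cite[Theorem 2.8]{TT}, $E$ is a Morse-Bott function for all $p,q$, and the homology of every sublevel set injects into that of $\Pa(p,q)$. For conjugate pairs the injectivity follows by moving $q$ slightly.

A \emph{critical manifold} is a component of the critical set, and $K(\gamma)$ denotes the one through the geodesic $\gamma$. The Poincar\'e series satisfy
\begin{equation}\label{eq:perfect}
\sum_{K\subset\Pa(p,q)}t^{\ind K}P_K(t)=P_{\Omega M}(t).
\end{equation}
In particular only one critical manifold has index zero, so that the cut point along a geodesic is its first conjugate point.

As $M\times M$ is simply connected, all the groups $H_*(\Pa(p,q))$ are canonically identified with the Hopf algebra $A=H_*(\Omega M)$. Reversal of paths induces its antipode $a\mapsto\bar a$. For $0\neq a\in A$ let $\ell_a(p,q)$ be the least $r\geq0$ such that $a$ is carried by $\{E\leq r^2\}$. The function $\ell_a$ is continuous on $M\times M$. By perfectness, the length of a geodesic of index $j$ is a value of some $\ell_a$ with $a\in A_j$. Hence geodesics of bounded index have bounded length.

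Let $K\subset\Pa(p_0,q_0)$ be a critical manifold. In a finite dimensional approximation we can solve the critical point equation in the directions normal to $K$ by the implicit function theorem. This gives a neighborhood $U$ of $K$ in $H^1([0,1],M)$ and, for $(p,q)$ near $(p_0,q_0)$, a smooth family of compact submanifolds $K_{p,q}\subset U\cap\Pa(p,q)$ with $K_{p_0,q_0}=K$. The geodesics in $U\cap\Pa(p,q)$ are exactly the critical points of $E|_{K_{p,q}}$, with the same nullities. They form an open and closed subset of the critical set, and we obtain

\begin{lem}\label{lem:near}
If a geodesic $\gamma\in\Pa(p,q)$ is sufficiently close to $K$, then $K(\gamma)\subset K_{p,q}$. Equality holds if $\dim K(\gamma)=\dim K$.
\end{lem}

\begin{red}
A compact submanifold $K$ of a round sphere is taut if all its nondegenerate height functions are perfect. We use the following results, for which \cite{CR} is a general reference.
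\begin{itemize}
\item[(T1)] If $K$ is taut with total Betti number two, it is a round sphere \cite{CL}.
\item[(T2)] If $K$ is taut, then every height function is a perfect Morse-Bott function and its critical manifolds are taut \cite{Oz}.
\item[(T3)] A taut manifold of dimension $2d$ that is $(d-1)$-connected but not $d$-connected is diffeomorphic to $S^d\times S^d$ or to a projective plane \cite{Ba, Th}. By perfectness, the hypothesis holds if the homology is nonzero exactly in the degrees $0,d,2d$.
\item[(T4)] A compact embedded Dupin hypersurface of a sphere with three distinct principal curvatures at every point is Lie equivalent to an isoparametric one \cite{Mi}. By Cartan's theorem, the latter is a tube around the standard embedding of a projective plane $\K P^2$.
\end{itemize}
\end{red}

The next lemma is an analogue of (T2). For left invariant metrics it is contained in \cite[Proposition 2.3]{W26a}.

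\begin{lem}\label{lem:taut}
Let $K\subset\Pa(p,q)$ be a critical manifold of nonconstant geodesics. Then the initial and the terminal directions define taut embeddings of $K$ into $S_pM$ and $S_qM$.
\end{lem}

\begin{proof}
Both maps are embeddings by the Morse-Bott property, and by symmetry we may consider the second. Let $w\in T_qM$ define a nondegenerate height function. On $K_{p,\exp(\varepsilon w)}\cong K$ the energy is
\begin{equation}\label{eq:first}
E(K)+2\varepsilon\, g(\dot\gamma(1),w)+O(\varepsilon^2)
\end{equation}
in the $C^2$ sense. For small $\varepsilon\neq0$ it is therefore a Morse function with as many critical points as the height function.

Choose regular values $a<E(K)<b$ with no other critical value between them. The homology of the corresponding pair of sublevel sets does not change for small $\varepsilon$. By perfectness, neither does the sum of the total Betti numbers of the critical manifolds between $a$ and $b$. By the Morse-Bott inequalities, the contribution of each of the original critical manifolds cannot decrease. So each contribution is unchanged, and the height function is perfect.
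\end{proof}

\begin{lem}\label{lem:cut}
Let $q$ be a nearest cut point of $p$. Then the terminal directions of the minimizing geodesics from $p$ to $q$ form a great sphere of positive dimension.
\end{lem}

\begin{proof}
These geodesics form a critical manifold $K\subset S_qM$, and $\dim K>0$ because $q$ is conjugate to $p$. For almost all $w\in T_qM$ the height function is nondegenerate and has zero as a regular value. If it had two critical points of negative height, \eqref{eq:first} would give two geodesics from $p$ to $\exp(\varepsilon w)$ shorter than the injectivity radius at $p$. The same applies to $-w$. So there are only two critical points, and their heights have opposite signs. Thus $K$ is a round sphere that lies in no open hemisphere.
\end{proof}

\begin{lem}\label{lem:generic}
For $j\geq0$ let $\mathcal R_j\subset M\times M$ be the set of pairs between which every geodesic of index at most $j$ is nondegenerate. Then $\mathcal R_j$ is open, dense and connected.
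\end{lem}

\begin{proof}
The degenerate geodesics of index at most $j$ form a compact set, so $\mathcal R_j$ is open. Its complement consists of critical values of $(\pi,\exp):TM\to M\times M$. Near a point of corank one the singular set of this map is a smooth hypersurface \cite{Wa}. The hypersurface contains the one-dimensional fibers through its points, so the restricted map has rank at most $2n-2$. At all other singular points the map itself has rank at most $2n-2$. By \cite[3.4.3]{F} the set of critical values has Hausdorff dimension at most $2n-2$. A closed set of this dimension has a dense and connected complement.
\end{proof}

\subsection{Linking Cycles and Reversal}

From now on we assume $(*)$ with $d\in\{1,2,4,8\}$, so that $n=3d+2$.

\begin{lem}\label{lem:hopf}
We have $P_{\Omega M}(t)=(1-t^d)^{-1}(1-t^{2d})^{-1}$. Let $x$ generate $A_d$. The nonzero elements of $A_{2d}$ are $x^2$, a class $\beta$, and $\bar\beta=\beta+x^2$. Among them only $x^2$ is primitive, and $A_{3d}$ contains no nonzero primitive element.
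\end{lem}

\begin{proof}
For reasons of degree, $H^*(M)$ is the exterior algebra on $y$ and $y'=\Sq^dy$. The Eilenberg-Moore spectral sequence for $H^*(\Omega M)$ is a spectral sequence of Hopf algebras \cite{Sm}, and it starts with the divided power algebra on the suspensions $\sigma y$ and $\sigma y'$. A first nonzero differential would map an indecomposable element to a primitive one. The latter has degree at most $2d$, while the former would be at least a fourth divided power. So the sequence collapses. This gives the Poincar\'e series, $\sigma y'\neq0$ and, dually, $x^2\neq0$.

Since $(\sigma y)^2=\Sq^d\sigma y=\sigma y'$, there is a class $\beta\in A_{2d}$ with reduced coproduct $x\otimes x$. Hence $\bar\beta=\beta+x^2$, whereas $x^2$ is primitive. The reduced coproducts of $x^3$ and $x\beta$ are $x\otimes x^2+x^2\otimes x$ and $x\otimes\bar\beta+\bar\beta\otimes x$. They are linearly independent, and $\dim A_{3d}=2$.
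\end{proof}

By \eqref{eq:perfect}, all indices and nullities are multiples of $d$, and the homology of every critical manifold lies in degrees divisible by $d$. In particular, by Lemma \ref{lem:taut} and (T1), \emph{the initial directions of a critical manifold of dimension $d$ form a round sphere, and so do its terminal directions.}

\begin{prop}\label{prop:reversal}
On all of $M\times M$ we have $\ell_{x^2}=\max(\ell_\beta,\ell_{\bar\beta})$. Thus a sublevel set that carries $x^2$ carries all of $A_{2d}$.
\end{prop}

\begin{proof}
Call a geodesic segment $\gamma$ a \emph{$j$-segment} if $\nul\gamma>0$ and $\ind\gamma+\nul\gamma=jd$. Along a unit speed geodesic, let $t_j(s)$ be the time of the $jd$-th conjugate point of the point at time $s$, counted with multiplicities. Thus $t=t_j(s)$ means that $\ind<jd\leq\ind+\nul$ on $[s,t]$. The function $t_j$ depends continuously on $s$ and on the geodesic. Since the condition is invariant under reversal, $t_j$ is an increasing homeomorphism of $\R$.

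By the index theorem, a proper subsegment $\gamma'$ of $\gamma$ has $\ind\gamma'+\nul\gamma'\leq\ind\gamma$. So if $\gamma:[0,l]\to M$ has index $jd$, then the $j$-segments in $\gamma$ are its restrictions to $[s,t_j(s)]$ with $0\leq s\leq t_j^{-1}(l)$. They form an arc.

We assign a class $c(\gamma)\in A_{2d}$ to every $2$-segment $\gamma$. If $\ind\gamma=0$, it is the fundamental class of $B=K(\gamma)$. Otherwise $\ind\gamma=\nul\gamma=d$. In this case choose a $1$-segment $\eta'$ in each $\eta\in K(\gamma)$, continuously in $\eta$, and replace $\eta'$ by an arbitrary element of $K(\eta')$. By Lemma \ref{lem:near} the resulting broken geodesics are parametrized by an $S^d$-bundle $B$ over $K(\gamma)$. Let $c(\gamma)$ be its fundamental class. Any two choices of the $\eta'$ are homotopic. Hence $c(\gamma)$ is well defined, and the reversed segment has the class $\overline{c(\gamma)}$.

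Now let $\hat\gamma$ be a nondegenerate geodesic of index $2d$ and let $\gamma$ be its initial $2$-segment. Use initial $1$-segments to construct $B$, and append the rest of $\hat\gamma$ to all paths in $B$. The result is the Bott-Samelson cycle of $\hat\gamma$, cf. \cite{BS} and \cite[Section 2.3]{W14}. It is a smooth closed manifold of paths of energy $E(\hat\gamma)$, and its only unbroken member is $\hat\gamma$. Its tangent space there is a $2d$-dimensional space of broken Jacobi fields on which the index form vanishes. In a finite dimensional approximation it is therefore transversal to the stable manifold, so it represents the generator of the local homology at $\hat\gamma$. By perfectness, $c(\gamma)\neq0$. Every $2$-segment arises in this way, so $c$ never vanishes.

We claim that $c$ is locally constant on the space of $2$-segments. Near a $2$-segment of index $d$ all $2$-segments have index $d$, and $B$ varies continuously by Lemma \ref{lem:near}. Let $\gamma$ be close to a $2$-segment $\gamma_0$ of index zero. Then $K(\gamma)$ lies close to $K(\gamma_0)$. No proper subsegment of an element of $K(\gamma_0)$ is degenerate. So if $\gamma$ has index $d$, each $\eta'$ is almost all of $\eta$, and $K(\eta')$ lies close to $K(\gamma_0)$ as well. Thus $B$ lies in a small tubular neighborhood of $K(\gamma_0)$, and $c(\gamma)$ is a multiple of $c(\gamma_0)$. As it is nonzero, the claim follows.

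Consequently all $2$-segments in a nondegenerate geodesic $\hat\gamma$ of index $2d$ have the same class, which we denote by $c(\hat\gamma)$. It is locally constant in $\hat\gamma$ and compatible with reversal. A pair $(p,q)\in\mathcal R_{2d}$ is joined by exactly two geodesics $\gamma_1,\gamma_2$ of index $2d$. By the above description of their cycles, $c(\gamma_1),c(\gamma_2)$ is a basis of $A_{2d}$, the number $\ell_{c(\gamma_i)}(p,q)$ is the length of $\gamma_i$, and $\ell_{c(\gamma_1)+c(\gamma_2)}(p,q)$ is the larger of the two lengths.

By Lemma \ref{lem:generic} the set $\{c(\gamma_1),c(\gamma_2)\}$ does not depend on $(p,q)$. Comparing $(p,q)$ with $(q,p)$, we see that it is invariant under the antipode. The only such basis is $\{\beta,\bar\beta\}$. This proves the formula on $\mathcal R_{2d}$, and by continuity everywhere.
\end{proof}

\subsection{The Shortest Loops}

In $\Pa(p,p)$ the critical manifold of index zero is the constant loop. By \eqref{eq:perfect} there is exactly one critical manifold $C(p)$ of index $d$. Its loops have length $L(p)=\ell_x(p,p)$, and reversal defines a free involution $\iota$ of $C(p)$.

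\begin{prop}\label{prop:loops}
The manifold $C=C(p)$ has dimension $3d$ and Poincar\'e polynomial $1+2t^d+2t^{2d}+t^{3d}$. The involution $\iota$ acts nontrivially on $H_d(C)$, and $H^{2d}(C)$ is spanned by squares.
\end{prop}

\begin{proof}
Let $r$ be the injectivity radius at $p$ and let $q$ be a nearest cut point. By Lemma \ref{lem:cut} the minimizing geodesics from $p$ to $q$ form a sphere $K$. Its fundamental class is a nonzero primitive element of $A$. By Lemma \ref{lem:hopf} its dimension is not $3d$. Nor is it $2d$, since the lowest sublevel set would then carry $x^2$ but not $\beta$. It is not $n-1$, since $M$ is not homeomorphic to a sphere. Hence $\dim K=d$ and $[K]=x$. Appending a fixed minimizing geodesic from $q$ to $p$ shows that $L(p)\leq2r$. No nonconstant geodesic loop at $p$ is shorter than $2r$, so $L(p)=2r$.

The midpoint $q$ of a loop in $C$ is therefore a nearest cut point. By Lemma \ref{lem:cut}, every minimizing geodesic from $p$ to $q$ extends to a loop of length $2r$, and by connectedness these loops lie in $C$. So the midpoint map $C\to M$ has $d$-spheres as fibers, and the kernel of its differential has dimension $d$. Its image is a closed submanifold $N$. The directions at the midpoints identify $C$ with the sphere bundle of a subbundle $\xi\subset TM|_N$ of rank $d+1$, and $\iota$ with the fiberwise antipodal map.

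The exponential map on the disc bundle of radius $r$ in $\xi$ sends the boundary to $p$. So it defines a map from the Thom space of $\xi$ to $M$. Each fiber sphere represents $x$, and $\langle\sigma y,x\rangle=1$, so $y$ pulls back to the Thom class. From $y^2=0$ we get $w_{d+1}(\xi)=0$. Thus $H^*(C)$ is a free $H^*(N)$-module on generators of degrees $0$ and $d$. In particular $H_d(C)\neq0$.

The sublevel sets below the length $2r$ are contractible. So $\{E\leq4r^2\}$ is homotopy equivalent to the wedge of the Thom spaces of the negative bundles at this level. Its homology in degree $2d$ is the direct sum of $H_d(C)$ and of one spherical class for each critical manifold of index $2d$ at this level. The image of $H_d(C)$ in $A_{2d}$ is nonzero and invariant under the antipode, so it contains $x^2$. Spherical classes are primitive, so by injectivity there are no further summands. Proposition \ref{prop:reversal} now gives $H_d(C)\cong A_{2d}$, with $\iota$ acting as the antipode.

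Hence $H^d(N)$ is generated by one class $h\neq0$, and there is a class $u\in H^d(C)$ with $\iota^*u=u+h$. The class $u\cdot\iota^*u=u^2+hu$ is pulled back from $C/\iota$, as one sees from Steenrod's external square and the equivariant map $(\mathrm{id},\iota):C\to C\times C$. So is $h$. Any class of top degree that is pulled back from $C/\iota$ vanishes, because the covering has degree two. (This last observation is used in a similar way in \cite{W26b}.)

As $C$ embeds into $S^{3d+1}$ and is not a sphere, $\dim N$ is $d$ or $2d$. In the first case $u^2=hu\neq0$ and $b_d(C)=2$, which contradicts Lemma \ref{lem:taut} and (T3). So $\dim N=2d$, and $h^2\neq0$ by Poincar\'e duality. Now $h(u^2+hu)=0$ gives $hu^2=h^2u\neq0$, while $h^3=0$. Therefore $u^2,h^2$ is a basis of $H^{2d}(C)$.
\end{proof}

Let $C_p\subset S_pM$ be the set of initial directions of $C(p)$ and set $Z=\bigcup_pC_p$.

\begin{prop}\label{prop:closed}
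The function $L$ is constant and all loops in $C(p)$ are closed geodesics. The set $Z$ is a smooth subbundle of $SM$ that is invariant under the geodesic flow. Each $C_p=-C_p$ is a Dupin hypersurface with three principal curvatures of multiplicity $d$.
\end{prop}

\begin{proof}
A limit of geodesic loops of index $d$ is nonconstant and has index at most $d$, hence equal to $d$. So $Z$ is compact. Lemma \ref{lem:near} gives $C(p)=C(p_0)_{p,p}$ for $p$ near $p_0$. Thus $Z$ and $L$ are smooth, and the loops of index $d$ form an open and closed subset of the space of all geodesic loops.

By the first variation formula, the loop with initial direction $v\in C_p$ has terminal direction $v+\grad L$. If $\grad L\neq0$ at $p$, the equation $\|v+\grad L\|=1$ puts the hypersurface $C_p\subset S_pM$ into a hyperplane, and $C_p$ is a sphere. So $L$ is constant and the loops are closed. Shifting the base point along a loop does not leave the open and closed set above, so $Z$ is invariant. Moreover, $\iota$ becomes the map $v\mapsto-v$.

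By Lemma \ref{lem:taut} and (T2), each principal space of $C_p$ is the tangent space of a critical manifold $K$ of a height function. Its dimension and index are multiples of $d$, and $K\neq C_p$. Suppose that $\dim K=2d$. After changing the sign of the height function, $K$ is its set of minima, so $H^*(C_p)\to H^*(K)$ is onto. Hence the top class of $K$ is a square, and $K$ is a projective plane by (T3). But $K$ lies in a hypersphere $S^{3d}$. This is impossible, since the normal Stiefel-Whitney class of degree $d$ of a projective plane is nonzero. So all multiplicities equal $d$. Each principal curvature is constant along its leaves, since these are the manifolds $K$.
\end{proof}

\section{The Cubic Form}
\label{sec:three}

\subsection{An Algebraic Description}

\begin{red}
Let $J$ be the Jordan algebra of Hermitian $3\times3$ matrices over $\K$, with product $\circ$ and unit $I$, see \cite{FK}. Its primitive idempotents $m$ form the projective plane $\K P^2$. Every element can be written as $\sum\mu_im_i$ with a \emph{frame} $m_1,m_2,m_3$ of orthogonal primitive idempotents.

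Multiplication by $m$ has the eigenspace decomposition $J=\R m\oplus J_{1/2}(m)\oplus J_0(m)$. Here $J_{1/2}(m)=T_m\K P^2$. The space $J_0(m)$ is the algebra of Hermitian $2\times2$ matrices. It has dimension $d+2$ and unit $I-m$, and its determinant $\det_2$ is a Lorentzian quadratic form. For $\psi\in J_{1/2}(m)$ and $U\in J_0(m)$ we have
\begin{equation}\label{eq:det}
\det(\mu m+\psi+U)=\mu\,{\det}_2U-\tr(U\circ D(\psi)).
\end{equation}
Here $D(\psi)\in J_0(m)$ is the adjugate of the $2\times 2$ matrix $\psi\psi^*$, with $\psi$ regarded as a column. It is quadratic in $\psi$, and $\det_2D(\psi)=0$ and $\tr D(\psi)=\frac12\tr(\psi\circ\psi)$.
\end{red}

We equip $J$ with the Lorentzian inner product
\[
G(a,b)=\tr(a\circ b)-\tfrac12\tr a\,\tr b .
\]
Note that $G(I-m,a)=-\tr(m\circ a)$. The vectors $I-m=\frac23I-(m-\frac13I)$ are null, and they generate the cone over a standard embedding of $\K P^2$ into a sphere of $I^\perp$. The orthogonal complement of the tangent space of this cone at $I-m$ is $J_0(m)$.

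As $M$ is simply connected, we can choose unit normal fields $\nu$ of the hypersurfaces $C_p\subset S_pM$ that depend smoothly on $p$.

\begin{prop}\label{prop:jordan}
The bundle $TM\oplus\R$ has the structure of a smooth, locally trivial bundle of Jordan algebras with fiber $J$, such that $G=g-dt^2$ and
\[
C_p=\{v\in S_pM\mid\det v=0\}.
\]
If $v\in C_p\cap J_0(m)$, then $I-m$ is a positive multiple of $(\nu(v),1)$. Moreover, $T_pM$ is the kernel of $\tr(\rho\circ\,\cdot\,)$ for a positive definite element $\rho=\rho(p)$.
\end{prop}

\begin{proof}
We work in the space $\R\oplus T_pM\oplus\R$ of Lie sphere geometry, with quadratic form $-s^2+\|w\|^2-t^2$, and we set $e_0=(1,0,0)$. Let $\kappa_1>\kappa_2>\kappa_3$ be the principal curvatures of $C_p$. Its curvature spheres are the null lines
\[
k_i(v)=\R\big(\kappa_i(v)(1,v,0)+(0,\nu(v),1)\big).
\]
For Cartan's hypersurface $k_i$ is spanned by $(\cos r_i,f_i,\sin r_i)$. Here $r_i$ is constant and the focal map $f_i$ is a sphere bundle over a standard $\K P^2$. In that case the following statements are immediate, with $w_i=(-\sin r_i,0,\cos r_i)$.
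\begin{itemize}
\item The image of $k_i$ spans a hyperplane $w_i^\perp$. The lines $\R w_i$ are distinct and lie in a negative definite plane $\Pi$.
\item There is an isometry $w_i^\perp\cong(J,G)$ under which $\Pi\cap w_i^\perp$ is $\R I$ and $k_i$ is a sphere bundle over the set of lines $\R(I-m)$.
\item The fibers of $k_1,k_2,k_3$ span the homology in degree $d$.
\end{itemize}
These statements are Lie invariant, so they hold for $C_p$ by (T4).

We have $\nu(-v)=\pm\nu(v)$. With the minus sign, $\iota$ would preserve each curvature foliation and act trivially on $H_d(C_p)$, contrary to Proposition \ref{prop:loops}. So $\nu(-v)=\nu(v)$ and $\kappa_i(-v)=-\kappa_{4-i}(v)$. Hence $k_i(-v)=Rk_{4-i}(v)$, where $R$ is the reflection that changes the sign of $e_0$. It follows that $R$ interchanges $\R w_1$ and $\R w_3$ and preserves $\R w_2$. Thus $e_0\in\Pi$, and $w_2$ is orthogonal or parallel to $e_0$.

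If $w_2$ were orthogonal to $e_0$, then $R$ would act on $w_2^\perp\cong J$ as the reflection that changes the sign of $I$. The set of all $m-\frac13I$ would then be invariant under $-1$, which it is not. So $w_2^\perp=e_0^\perp=T_pM\oplus\R$ and $\kappa_2=0$. We obtain an isometry $T_pM\oplus\R\cong J$ under which the lines $\R(\nu(v),1)$ are the lines $\R(I-m)$. We fix its sign so that the corresponding rays agree.

The Jordan structure is canonical. Indeed, $\Pi$ determines $I$, and the cone determines the spaces $J_0(m)$. The determinant is the only cubic form that vanishes on all of them and has $\det I=1$. Finally, $I$ and $\det$ determine the product. All these data depend smoothly on $p$. Local triviality follows because the orbits of the compact group $O(I^\perp)$ in the space of products are embedded.

Let $v\in C_p$ with $k_2(v)=\R(I-m)$. The vector $v$ is orthogonal to $\nu(v)$ and to the image of $d\nu_v$, hence to the tangent space of the cone. So $v\in J_0(m)$. Since $J_0(m)$ contains the null vector $I-m$, its intersection with $T_pM$ has dimension $d+1$. The unit sphere of this intersection must then be the fiber of $k_2$. The union of the spaces $J_0(m)$ is the zero set of $\det$, which gives the description of $C_p$.

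Write $T_pM=\ker\tr(\rho\circ\,\cdot\,)$. A primitive idempotent lies in infinitely many of the spaces $J_0(m)$, while the fibers of $k_2$ are disjoint. So $T_pM$ contains no primitive idempotent. Hence $\tr(\rho\circ m)$ has constant sign on $\K P^2$, and we may take $\rho$ positive definite.
\end{proof}

We normalize $\rho$ by $\tr\rho=3$. It will take some work to show that $\rho=I$. For the moment, positivity tells us that no nonzero element of $T_pM$ is semidefinite. So on a neighborhood of $Z$ in $TM$ we have a smooth decomposition $v=\sum\mu_im_i$ with $\mu_1>\mu_2>\mu_3$, and $Z$ is given by
\[
\mu_2=0,\qquad\mu_1-\mu_3=\sqrt2 .
\]
For orthogonal $m,m'$ the plane $\spn(m,m')$ meets $T_pM$ in a line. Therefore $(m_1,m_3)$ is a diffeomorphism from $C_p$ onto the manifold of such pairs.

Let $\f_1$ be the foliation of $Z$ with the leaves
\[
S_p(m)=\{v\in C_p\mid m_1(v)=m\},
\]
and define $\f_3=-\f_1$ in the same way using $m_3$. The $d$-manifold $S_p(m)$ lies in the $(d+2)$-dimensional space
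\[
V_p(m)=T_pM\cap(\R m\oplus J_0(m))
\]
and satisfies $G(m,v)=1/\sqrt2$. So it is a round sphere that spans $V_p(m)$.

We identify $TM$ with $T^*M$ and denote the Liouville form by $\alpha$ and the symplectic form by $\omega$. Let $X$ be the Hamiltonian field of $H=\frac12\|v\|^2$, so that its flow $\Phi^t$ is the geodesic flow. Near $Z$ consider the functions
\[
h_i(v)=\mu_i-\tfrac12\tr v=G(m_i,v)
\]
and their Hamiltonian fields $W_i$. A local trivialization turns $v$ into a $J$-valued function on $TM$, and then
\begin{equation}\label{eq:dh}
dh_i=G(m_i,dv),\qquad dH=\sum\mu_i\,dh_i .
\end{equation}
In particular $z_i=\pi_*W_i$ is the $G$-orthogonal projection of $m_i$ to $T_pM$. Along $Z$ we have
\begin{equation}\label{eq:X}
X=\mu_1W_1+\mu_3W_3 .
\end{equation}
There $z_1+z_3$ is a positive multiple of $\nu$, so $z_1,z_3$ is a basis of the normal plane $\spn(v,\nu)$ of $C_p$ in $T_pM$.

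Thus $Z$ is the regular level set $h_1=-h_3=1/\sqrt2$. Since $X$ is tangent to $Z$, equation \eqref{eq:X} shows that
\begin{equation}\label{eq:onZ}
W_1h_3=-W_3h_1=0\quad\text{on }Z.
\end{equation}
Hence $W_1$ and $W_3$ are tangent to $Z$ and span the $\omega$-orthogonal complement of $TZ$.

\subsection{The Main Tool}

Our aim is to show that the flow of $W_1$ preserves $\f_1$. We first need a rigidity property of the spheres $S_p(m)$, which we prove for a dense set of them.

\begin{dfn}
The leaf $S_p(m)$ is \emph{generic} if the component of $\rho(p)$ in $J_0(m)$ is not a multiple of $I-m$, or if $\rho=I$ on a neighborhood of $p$.
\end{dfn}

The component in question is a multiple of $I-m$ exactly when $\tr(\rho\circ\,\cdot\,)$ is constant on the projective line orthogonal to $m$. Any two points lie on a line. So if $\rho(p)\neq I$, this happens only for $m$ in a proper analytic subset of $\K P^2$. It follows that the generic leaves are dense in $Z$.

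\begin{lem}\label{lem:rigid}
Let $S_p(m_0)$ be generic. If a round $d$-sphere $\Sigma\subset C_q$ is sufficiently close to $S_p(m_0)$ in the Hausdorff distance of $Z$, then $\Sigma$ is a leaf of $\f_1$.
\end{lem}

\begin{proof}
We work in a local trivialization. The linear span $V$ of $\Sigma$ has dimension $d+2$ and is close to $V_p(m_0)$. The cone over $\Sigma$ is the zero set of a Lorentzian quadratic form $Q(v)=G(v,v)-\lambda(v)^2$ on $V$, where $\lambda$ is linear. The determinant vanishes on this cone, so $\det|_V$ is the product of $Q$ and a linear form.

For $\Sigma=S_p(m_0)$ and $v=\mu m_0+U$ we have $Q=-2\det_2U$ and $\det v=-\frac12\mu Q$. By continuity the linear factor is nonzero for nearby $\Sigma$. Its kernel $V_0$ is a $(d+1)$-dimensional space of singular elements, close to $T_pM\cap J_0(m_0)$.

Fix a unit vector $U_0\in V_0$. It lies in $J_0(m)$ for some $m$ close to $m_0$, and we claim that $V_0\subset J_0(m)$. The space $V_0$ is the graph of linear maps $\mu(U),\psi(U)$ over a hyperplane $F\subset J_0(m)$ on which $\det_2$ is negative definite. Both maps vanish at $U_0$. By \eqref{eq:det},
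\[
\mu(U)\,{\det}_2(U+tU_0)=\tr\big((U+tU_0)\circ D(\psi(U))\big)
\]
for all $U\in F$ and $t\in\R$. The coefficient of $t^2$ gives $\mu=0$.

So the linear form $\varphi_U=\tr(\,\cdot\,\circ D(\psi(U)))$ on $F$ vanishes at $U$. Adding elements of $\ker\psi$ to $U$ shows that it vanishes on $\ker\psi$ too. If $\psi(U)\neq0$, then $\varphi_U\neq0$. Indeed, the hyperplane of $J_0(m)$ orthogonal to $D(\psi(U))$ for the trace form contains the adjugate of this matrix, which is a null vector of $\det_2$. So this hyperplane is not $F$.

If $\psi\neq0$, then $U\mapsto\varphi_U$ defines an even, nowhere vanishing tangent vector field on the unit sphere of $F/\ker\psi$, for any inner product. Normalizing it gives an even self-map of this sphere that is homotopic to the identity. This is impossible, since even maps have even degree. The claim follows.

We can now write the elements of $V$ as $v=s(m+\psi)+U$ with one fixed small $\psi\in J_{1/2}(m)$. Here $(U,s)\in J_0(m)\oplus\R$ is subject only to the equation of $T_qM$, which reads
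\begin{equation}\label{eq:hyper}
\tr(\rho_0\circ U)+rs=0 .
\end{equation}
The element $\rho_0$ is the component of $\rho(q)$ in $J_0(m)$ and is positive definite there, and $r=\tr(\rho\circ(m+\psi))>0$. Set $D=D(\psi)$. Then $\det v=s(\det_2U-s\tr(U\circ D))$ and
\[
G(v,v)=-2\,{\det}_2U+\tfrac12(\tr U-s)^2+2s^2\tr D .
\]
Hence, for a constant $c$ close to $1$,
\[
cQ=-\tfrac2s\det v=G(v,v)-\tfrac12(\tr U-s)^2-2s\big(s\tr D-\tr(U\circ D)\big).
\]
On $V_0=\{s=0\}$ this says $(1-c)G=\frac12(\tr U)^2-c\lambda^2$. The right hand side is not definite, as $\dim V_0\geq2$. So $c=1$, and $\sqrt2\lambda=\pm(\tr U-s+2\tau s)$ on $V$ for some $\tau\in\R$. Substituting this, we find that
\[
\tr\big(U\circ(D+\tau(I-m))\big)+(\tau^2-\tau-\tr D)s=0\quad\text{on }V.
\]
This equation is a multiple of \eqref{eq:hyper}. So for some $k\in\R$,
\begin{equation}\label{eq:two}
D+\tau(I-m)=k\rho_0,\qquad\tau^2-\tau-\tr D=kr .
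\end{equation}

If $\rho(q)=I$ or $k=0$, then $D$ is a multiple of $I-m$, and $\det_2D=0$ gives $D=0$. Otherwise $k\neq0$ and, by genericity, $\rho_0$ stays away from the multiples of $I-m$. Since $D$ is small, so are $k$ and $\tau$. The eigenvalues of $k\rho_0$ are $\tau$ and $\tau+\tr D$, so both have the sign of $k$. But then $\tau^2-(\tau+\tr D)$ has the opposite sign, because $\tr D\geq0$ and $|\tau|<1$. This contradicts \eqref{eq:two}.

Thus $D=0$ and $\psi=0$. So $V=V_q(m)$ and $Q=-2\det_2U$, which means that $\Sigma=\pm S_q(m)$. As $\Sigma$ is close to $S_p(m_0)$, the sign is positive.
\end{proof}

\begin{prop}\label{prop:tool}
In every local trivialization, the derivative $W_1m_1$ is constant on each leaf of $\f_1$. Hence the flow of $W_1$ on $Z$ preserves $\f_1$. Likewise, the flow of $W_3$ preserves $\f_3$.
\end{prop}

\begin{proof}
The leaves of $\f_1$ are the fibers of the submersion $(\pi,m_1)$, and $\pi_*W_1=z_1$ is constant on them. So the first statement implies the second. The third follows by applying $v\mapsto-v$. By continuity it suffices to consider a generic leaf $S\subset C_p$.

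\emph{Step 1: Iterates of the return map.} The function $f=h_1+h_3=-\mu_2$ defines $Z$ in $SM$. Let $Y=W_1+W_3$ and let $\Psi^\theta$ be its flow on $Z$. Note that $\alpha(Y)=g(v,z_1+z_3)=0$.

The map $\Phi^L:SM\to SM$ fixes $Z$ pointwise. So along $Z$ we have $d\Phi^L=\mathrm{id}+df\otimes Y'$ for some vector field $Y'$. Since $\Phi^L$ preserves $\alpha$ and $\omega$, the field $Y'$ is $\omega$-orthogonal to $TZ$ and $\alpha(Y')=0$. Thus $Y'=aY$ for a function $a$ on $Z$. This function has no zero. Otherwise $d\Phi^L$ would fix the vertical vector $\nu$, and a loop in some $C(p')$ would have nullity greater than $3d$.

Identify a neighborhood of $Z$ in $SM$ with a product of $Z$ and an interval, using $f$ and a retraction $\zeta$ onto $Z$ that preserves foot points. In the rescaled coordinates $(\zeta,\delta)$ with $\delta=kf$, the map $\Phi^L$ depends smoothly on $1/k$ up to $1/k=0$. In charts it has the form
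\[
(\zeta,\delta)\mapsto(\zeta,\delta)+\tfrac1k\big(\delta\,a(\zeta)Y(\zeta),\ \delta^2b(\zeta)\big)+O(k^{-2})
\]
with a smooth function $b$. By the convergence of Euler's method, for small $|\delta|$ its $k$-th iterate converges with all derivatives to the time one map of the vector field $(\delta aY,\delta^2b)$. The first component of this limit is $\Psi^{\theta(\zeta,\delta)}(\zeta)$, where $\theta(\zeta,0)=0$ and $\partial_\delta\theta(\zeta,0)=a(\zeta)\neq0$. So we may use $\theta$ instead of $\delta$ as a coordinate.

Restricting to the fiber over $p$, we obtain open embeddings $i_k:C_p\times(-\theta_0,\theta_0)\to S_pM$ such that
\begin{equation}\label{eq:limit}
i_k(v,\theta)\to v\qquad\text{and}\qquad\Phi^{kL}(i_k(v,\theta))\to\Psi^\theta(v)
\end{equation}
with all derivatives as $k\to\infty$.

\emph{Step 2: Critical manifolds of long geodesics.} For small $\varepsilon>0$ and large $k$ consider the maps
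\[
F_{\varepsilon,k}(v,\theta,t)=\varepsilon^{-1}\exp_p^{-1}\Big(\exp_p\big((kL+\varepsilon t)\,i_k(v,\varepsilon\theta)\big)\Big),
\]
where $\exp_p^{-1}$ denotes normal coordinates at $p$. Let first $k\to\infty$ and then $\varepsilon\to0$. By \eqref{eq:limit} these maps converge with all derivatives, on compact subsets of $C_p\times\R^2$, to
\[
F(v,\theta,t)=tv+\theta\,(z_1+z_3)(v).
\]
Up to a change of coordinates, $F$ is the map $(v,w)\mapsto w$ on the normal bundle of $C_p\subset T_pM$. Its corank is the nullity of the shape operator of $w$.

By \eqref{eq:X} we have $tX+\theta Y=W_1$ at the points of the sphere
\[
\hat S=\big\{\big(v,\,-\mu_3(v)/\sqrt2,\,1/\sqrt2\big)\ \big|\ v\in S\big\}.
\]
So $F$ takes the constant value $z_1$ on $\hat S$. All principal curvatures have multiplicity $d$, so $\ker dF=T\hat S$ there. In particular $\hat S$ is an isolated component of its fiber.

Fix $(v,\theta,t)\in\hat S$. The derivatives of $F_{\varepsilon,k}$ in the directions of $v$ and $\theta$ span a Lagrangian space of normal Jacobi fields along the geodesic $F_{\varepsilon,k}(v,\theta,\cdot)$ of the metric $\varepsilon^{-2}g$. These spaces converge to the space defined in the same way by $F$ along a Euclidean line. The limit has a focal point at time $t$, and focal points of Lagrangian spaces persist under small perturbations of the Jacobi equation and of the space (see \cite{Ly}). So $F_{\varepsilon,k}$ has singular points that tend to $(v,\theta,t)$.

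These singular points correspond to conjugate vectors of $\exp_p$. Their multiplicity is at most $d$ by semicontinuity of the rank, hence equal to $d$. Let $K_{\varepsilon,k}$ be the component of the fiber of $F_{\varepsilon,k}$ through such a point. Since $\hat S$ is isolated in its fiber, $K_{\varepsilon,k}$ eventually stays in any given neighborhood of $\hat S$. It therefore corresponds to a whole critical manifold of dimension $d$. Its tangent spaces are the kernels of $dF_{\varepsilon,k}$ and approach those of $\hat S$. So its projection to $\hat S$ is a local diffeomorphism, and hence onto. Thus $K_{\varepsilon,k}$ tends to $\hat S$ in the Hausdorff distance.

\emph{Step 3: Passing to the limit.} For fixed $\varepsilon$ let $K_\varepsilon$ be a Hausdorff limit of a subsequence of the $K_{\varepsilon,k}$. Then $K_\varepsilon\to\hat S$ as $\varepsilon\to0$. The initial directions of a $d$-dimensional critical manifold form a round sphere, and so do the terminal directions. By \eqref{eq:limit} these spheres converge to
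\begin{align*}
\Sigma_\varepsilon&=\{v\mid(v,\theta,t)\in K_\varepsilon\},\\
\Sigma'_\varepsilon&=\{\Phi^{\varepsilon t}\Psi^{\varepsilon\theta}(v)\mid(v,\theta,t)\in K_\varepsilon\}.
\end{align*}
Each of these sets lies in a single fiber of $Z$, and both tend to $S$ as $\varepsilon\to0$. For small $\varepsilon$ they are therefore round $d$-spheres, and by Lemma \ref{lem:rigid} they are leaves of $\f_1$. Consequently
\[
\varepsilon^{-1}\big(m_1(\Phi^{\varepsilon t}\Psi^{\varepsilon\theta}(v))-m_1(v)\big)
\]
is constant on $K_\varepsilon$. Letting $\varepsilon\to0$, we see that $(tX+\theta Y)m_1=W_1m_1$ is constant on $\hat S$.
\end{proof}

\subsection{Reduction of the Holonomy}

Fix a local trivialization. Every $a\in J$ defines a fiberwise linear function $G(a,v)$ on $TM$. Let $\Theta_v(a,b)$ be the derivative of $G(b,v)$ along the Hamiltonian field of $G(a,v)$, at the point $v\in T_pM$. It is a Poisson bracket of fiberwise linear functions. So it is skew in $a,b$ and \emph{linear in $v$}. By \eqref{eq:dh} we have $W_ih_j=\Theta_v(m_i,m_j)$.

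\begin{lem}\label{lem:theta}
Let $m,m',m''$ be a frame and let $\mathfrak a=T_pM\cap\spn(m,m',m'')$.
\begin{enumerate}
\item If $v\in T_pM\cap\spn(m+m',m'')$, then $\Theta_v$ vanishes on $J_0(m'')\times J_0(m'')$.
\item If $v\in\mathfrak a$, then $\Theta_v(a,b)=0$ for all $a,b\in\spn(m,m',m'')$.
\end{enumerate}
In particular the functions $h_i$ Poisson commute on a neighborhood of $Z$.
\end{lem}

\begin{proof}
Let $\chi$ be the constant value of $W_1m_1$ on $S_p(m)$. We differentiate $v\circ m_1=\mu_1m_1$ along $W_1$ at $v\in S_p(m)$ and pair the result with $w\in J_{1/2}(m)$ by the trace form. Since $w$ is traceless, we get
\begin{equation}\label{eq:chi}
\Theta_v(m,w)=2\tr\Big(\chi\circ\big(\tr(m\circ v)\,w-v\circ w\big)\Big).
\end{equation}
Both sides are linear in $v$, so \eqref{eq:chi} holds for all $v\in V_p(m)$.

For (1), write $e=m+m'$ and $v=\lambda e+\lambda''m''$. The primitive idempotents of $J_0(m'')$ are the elements $\frac12(e\pm u)$, where $u\in J_0(m'')$ is traceless and $u\circ u=e$. Let $w\in J_0(m'')$ be traceless and orthogonal to $u$. For $\tilde m=\frac12(e\pm u)$ we have $w\in J_{1/2}(\tilde m)$ and $v\in V_p(\tilde m)$. Moreover $\tr(\tilde m\circ v)=\lambda$ and $v\circ w=\lambda w$. So \eqref{eq:chi}, applied to $\tilde m$, gives $\Theta_v(e\pm u,w)=0$. The traceless part of $J_0(m'')$ has dimension $d+1\geq2$, so (1) follows.

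By (1), the linear function $v\mapsto\Theta_v(m,m')$ vanishes on the line $\mathfrak a\cap\spn(e,m'')$. By \eqref{eq:onZ} it vanishes on the line $\mathfrak a\cap\spn(m,m')$. Since $e\notin T_pM$, these lines span the plane $\mathfrak a$. Permuting the frame gives (2).
\end{proof}

We now use once more that the geodesics in $Z$ are closed.

\begin{lem}\label{lem:rho}
We have $\rho=I$. That is, $T_pM$ is the space of traceless elements.
\end{lem}

\begin{proof}
By Lemma \ref{lem:theta} the flows $\phi_1,\phi_3$ of $W_1,W_3$ on $Z$ commute and preserve the functions $\mu_i$. So \eqref{eq:X} and $\Phi^L|_Z=\mathrm{id}$ give
\[
T(v):=\phi_1^{L\mu_1(v)}(v)=\phi_3^{-L\mu_3(v)}(v).
\]
The map $T$ is a diffeomorphism of $Z$. It preserves $\omega|_Z$, because $W_1$ lies in the kernel of this form.

Let $e_1,e_3$ be nowhere vanishing local vector fields tangent to $\f_1,\f_3$. By Proposition \ref{prop:tool} and the two expressions for $T$,
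\[
T_*e_1=e_1'+\lambda_1W_1,\qquad T_*e_3=e_3'+\lambda_3W_3 .
\]
Here $e_i'$ is nowhere zero and tangent to $\f_i$, and $\lambda_1\circ T=L\,d\mu_1(e_1)$. The fibers $C_p$ are isotropic, so $\omega([e_1,e_3],e_3)=0$ and $\omega([e_1',e_3'],e_3')=0$. Applying $T$ to the first identity yields
\begin{equation}\label{eq:bracket}
\lambda_1\,\omega([W_1,e_3'],e_3')=\lambda_3\,\omega([W_3,e_1'],e_3').
\end{equation}

Let $a,b$ be vector fields tangent to the fibers. Then $\pi_*[W_i,a]=-dz_i(a)$. So, up to sign, $\omega([W_i,a],b)$ equals $G(dm_i(a),b)$. This is the Hessian of $h_i$ along the fiber, and it is symmetric in $a,b$. Since $dm_3(e_3')=0$, the right hand side of \eqref{eq:bracket} vanishes.

For the left hand side set $\dot m=dm_1(e_3')$, which is nonzero. Differentiating $v=\mu_1m_1+\mu_3m_3$ shows that $e_3'-\mu_1\dot m\in\spn(m_1,m_3)$. So $G(\dot m,e_3')=\mu_1\tr(\dot m\circ\dot m)>0$. Hence $\lambda_1=0$.

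Thus $\mu_1$ and $\mu_3=\mu_1-\sqrt2$ are constant on each leaf $S_p(m)$. From the equation $\mu_1\tr(\rho\circ m)+\mu_3\tr(\rho\circ m_3)=0$ we see that $\tr(\rho\circ\,\cdot\,)$ is constant on every line of $\K P^2$. So $\rho=I$.
\end{proof}

\begin{prop}\label{prop:parallel}
The cubic form $v\mapsto\det v$ on $TM$ is parallel.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rho}, a local trivialization identifies the tangent spaces isometrically with the traceless part of $J$. Write the equation of parallel transport in the direction $a$ as $\dot v=\Gamma_av$, with $\Gamma_a$ skew-symmetric. Then for $a,b,v\in T_pM$,
\[
\Theta_v(a,b)=g(\Gamma_av,b)-g(\Gamma_bv,a).
\]
Fix a frame $m,m',m''$ with plane $\mathfrak a$ as in Lemma \ref{lem:theta}, and let $v=m''-\frac13I$.

By part (1) of that lemma, the bilinear form $(a,b)\mapsto g(\Gamma_av,b)$ is symmetric on the traceless part of $J_0(m'')$. Every element $a$ of this space lies together with $v$ in the span of some frame. So part (2) gives
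\[
0=\Theta_a(a,v)=g(\Gamma_aa,v)=-g(\Gamma_av,a).
\]
Hence the bilinear form vanishes. The vectors $v$ and $b=m-m'$ span $\mathfrak a$, so $g(\Gamma_a\mathfrak a,\mathfrak a)=0$ for all traceless $a\in J_0(m'')$.

The same holds for $J_0(m)$ and $J_0(m')$, and the traceless parts of these three spaces span $T_pM$. So $g(\Gamma_a\mathfrak a,\mathfrak a)=0$ for all $a\in T_pM$ and all frames. Every $w\in T_pM$ lies in one of the planes $\mathfrak a$, and this plane also contains the gradient of $\det|_{T_pM}$ at $w$. Therefore $\det$ is constant under parallel transport.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose that $M$ is a Riemannian product of two manifolds of positive dimension. By $(*)$ the factors are $\Z_2$-homology spheres of dimensions $d+1$ and $2d+1$. The class $y$ comes from the first factor, so $\Sq^dy=0$, a contradiction. Thus $M$ is irreducible by de Rham's theorem.

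By Proposition \ref{prop:parallel} the holonomy group preserves the hypersurface $C_p$, so it is not transitive on $S_pM$. By the theorem of Berger and Simons \cite{Si}, $M$ is an irreducible symmetric space of rank at least two.

In a symmetric space every critical manifold of loops at $p$ is an orbit of the isotropy group \cite{BS}. As $C_p$ has codimension two in $T_pM$, the rank is two. The invariant cubic form restricts to a nonzero cubic invariant of the Weyl group, so the root system is $A_2$. By the classification \cite{He}, $M$ is one of the spaces $M_1,M_2,M_4,M_8$ up to scaling, and its dimension shows that it is $M_d$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By the index theorem all geodesics have even index. So the energy is a perfect Morse function for every pair of nonconjugate points, and Theorem A applies.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Theorem D of \cite{W14}, in the form proved in Section 3.4 of that paper, $\f$ is taut if and only if $N$ is pointwise taut. By Theorem A and \cite{BS}, this is the case if and only if $N$ is isometric to $M_d$ up to scaling.
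\end{proof}

\begin{thebibliography}{xxxxxxx}

\bibitem[Ba70]{Ba} T.F. Banchoff, \emph{The spherical two-piece property and tight surfaces in spheres}, J. Differential Geom. \textbf{4} (1970), 193--205.

\bibitem[Be78]{Be} A.L. Besse, \emph{Manifolds all of whose Geodesics are Closed}, Springer, Berlin, 1978.

\bibitem[BN07]{BN} M. Bobie\'nski and P. Nurowski, \emph{Irreducible $SO(3)$ geometry in dimension five}, J. Reine Angew. Math. \textbf{605} (2007), 51--93.

\bibitem[BS58]{BS} R. Bott and H. Samelson, \emph{Applications of the theory of Morse to symmetric spaces}, Amer. J. Math. \textbf{80} (1958), 964--1029.

\bibitem[BI94]{BI} D. Burago and S. Ivanov, \emph{Riemannian tori without conjugate points are flat}, Geom. Funct. Anal. \textbf{4} (1994), 259--269.

\bibitem[CR15]{CR} T.E. Cecil and P.J. Ryan, \emph{Geometry of Hypersurfaces}, Springer, New York, 2015.

\bibitem[CL57]{CL} S.-S. Chern and R.K. Lashof, \emph{On the total curvature of immersed manifolds}, Amer. J. Math. \textbf{79} (1957), 306--318.

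\bibitem[FK94]{FK} J. Faraut and A. Kor\'anyi, \emph{Analysis on Symmetric Cones}, Oxford Univ. Press, 1994.

\bibitem[F69]{F} H. Federer, \emph{Geometric Measure Theory}, Springer, New York, 1969.

\bibitem[GH91]{GH} K. Grove and S. Halperin, \emph{Elliptic isometries, condition (C) and proper maps}, Arch. Math. (Basel) \textbf{56} (1991), 288--299.

\bibitem[He78]{He} S. Helgason, \emph{Differential Geometry, Lie Groups, and Symmetric Spaces}, Academic Press, New York, 1978.

\bibitem[Le06]{Le} M. Leitschkis, \emph{Pointwise taut Riemannian manifolds}, Comment. Math. Helv. \textbf{81} (2006), 523--541.

\bibitem[Ly09]{Ly} A. Lytchak, \emph{Notes on the Jacobi equation}, Differential Geom. Appl. \textbf{27} (2009), 329--334.

\bibitem[MT91]{MT} M. Mimura and H. Toda, \emph{Topology of Lie Groups, I and II}, Transl. Math. Monogr. 91, Amer. Math. Soc., Providence, RI, 1991.

\bibitem[Mi84]{Mi} R. Miyaoka, \emph{Compact Dupin hypersurfaces with three principal curvatures}, Math. Z. \textbf{187} (1984), 433--452.

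\bibitem[N08]{N} P. Nurowski, \emph{Distinguished dimensions for special Riemannian geometries}, J. Geom. Phys. \textbf{58} (2008), 1148--1170.

\bibitem[OAI26]{OAI} OpenAI, \emph{The metric Blaschke theorem}, preprint (2026), github.com/openai/math.

\bibitem[Oz86]{Oz} T. Ozawa, \emph{On critical sets of distance functions to a taut submanifold}, Math. Ann. \textbf{276} (1986), 91--96.

\bibitem[Si62]{Si} J. Simons, \emph{On the transitivity of holonomy systems}, Ann. of Math. (2) \textbf{76} (1962), 213--234.

\bibitem[Sm70]{Sm} L. Smith, \emph{Lectures on the Eilenberg-Moore Spectral Sequence}, Lecture Notes in Math. 134, Springer, Berlin, 1970.

\bibitem[TT97]{TT} C.-L. Terng and G. Thorbergsson, \emph{Taut immersions into complete Riemannian manifolds}, in \emph{Tight and Taut Submanifolds}, Math. Sci. Res. Inst. Publ. 32, Cambridge Univ. Press, 1997, 181--228.

\bibitem[Th83]{Th} G. Thorbergsson, \emph{Highly connected taut submanifolds}, Math. Ann. \textbf{265} (1983), 399--405.

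\bibitem[Wa65]{Wa} F. Warner, \emph{The conjugate locus of a Riemannian manifold}, Amer. J. Math. \textbf{87} (1965), 575--604.

\bibitem[W14]{W14} S. Wiesendorf, \emph{Taut submanifolds and foliations}, J. Differential Geom. \textbf{96} (2014), 457--505.

\bibitem[W26a]{W26a} S. Wiesendorf, \emph{The first critical manifold and midpoint rigidity on pointwise taut Lie groups}, preprint, arXiv:2612.33375.

\bibitem[W26b]{W26b} S. Wiesendorf, \emph{Perfect quadratic forms on oriented two-planes and biinvariance in low rank}, preprint, arXiv:2612.40737.

\end{thebibliography}
\end{document}
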